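\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\bv}{\mathbf v}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Fl}{\mathrm{Fl}}

\begin{document}

\title[Counting plane curves of arbitrary genus and shape]{Counting plane curves of arbitrary genus\\ with a singular point of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the number of plane curves of any degree and any genus that pass through general points and have a singular point, at an unspecified position, with any number of branches, any multiplicities, and any pattern of tangencies. The same method counts plane curves of any genus with two multiple points or with any contact to an unspecified line. It also counts rational curves in $\PP^n$ with a flex, a tacnode, or any other condition along an unspecified flag. The main observation is that Mikhalkin's tropical curves determine the whole torus-equivariant class of a Severi variety, and not only its degree.
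\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

In this paper a curve is a reduced irreducible complex curve. We identify it with its normalization map $f\colon\Sigma\to\PP^n$, and its genus is the genus of $\Sigma$. The basic counting problem for plane curves is the following.

\begin{ques}\label{q1}
How many plane curves of degree $d$ and genus $g$ pass through $3d+g-1$ general points?
\end{ques}

It was solved for all $d$ and $g$ by Ran \cite{R}, by Caporaso and Harris \cite{CH}, and by Mikhalkin \cite{Mi}. The curves it counts have only nodes. Zinger \cite[Subsection~1.4]{Z} proposed to count curves with worse singular points, described by the following data. A \emph{shape} $\sigma$ consists of positive integers $m_1,\dots,m_s$ and a partition of $\{1,\dots,s\}$ into $r$ \emph{classes}. A curve has shape $\sigma$ at a point if it has $s$ branches there, the $k$th branch has multiplicity $m_k$, and two branches are tangent exactly when their labels are in the same class. We put $\mu=\sum m_k$.

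\begin{ques}\label{q2}
How many plane curves of degree $d$ and genus $g$ have a point of shape $\sigma$ and pass through the appropriate number of general points?
\end{ques}

If the position of the point is prescribed, this is a problem on a Hirzebruch surface, of the kind studied in \cite{R,V1}. The difficulty is that the point moves. Earlier work deals mostly with the two extremes of the range of $g$.

When the curve has few additional nodes, one can compute in the linear system of curves of degree $d$; see \cite{KP,Ka,Ke,BM}. For a fixed number of nodes and large $d$, the answer is a polynomial in $d$ \cite{LT,Re}.

When $g$ is small, one can compute on spaces of stable maps; see \cite{P,V2,Z,BCCMP}. Zinger's method applies to rational curves in any $\PP^n$ and to every shape without tangent branches.

The only formula we know for a moving singularity other than a node that is valid for all $d$ and $g$ is due to Ganor and Shustin \cite{GS}. They treat one ordinary cusp, on any toric surface, by classifying cuspidal tropical curves. They name $A_3$, $D_4$ and $E_6$ as further cases to be done.

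In higher dimensions, \cite[Subsection~1.4]{Z} lists the flex and the tacnode among the singularities that its method does not handle in general.

\begin{ques}\label{q3}
How many rational curves of degree $d$ in $\PP^n$ meet general linear subspaces and have a flex, a tacnode, or a point with a given vanishing sequence?
\end{ques}

We answer Question~\ref{q2} for all $d$, $g$ and $\sigma$, and Question~\ref{q3} for all $d$ and $n$.

\subsection{Outline of the method}

Let $T\subset B\subset G=GL_{n+1}$ be the diagonal torus and a Borel subgroup. Suppose that a singularity is described by orders of contact with the members of a flag. Once the flag is fixed, the curves form a $B$-invariant family. This family is a Severi variety of a toric variety, so its degree can be found tropically. To let the flag move, we need its $T$-equivariant class, which we then integrate over $G/B$.

This class is also tropical. Let $D$ be the dimension of a toric Severi variety of plane curves, and choose $D+k$ points in the tropical plane. Take a tropical curve through $D$ of them. Each of the other $k$ points lies in a region of the complement of the curve. That region corresponds to a monomial, and so to a character of $T$. We weight the tropical curve by its usual multiplicity times the product of these $k$ characters. Proposition~\ref{class} says that the sum of the weights is the $k$th equivariant degree of the Severi variety. Only trivalent tropical curves occur, and we never have to tropicalize a singular point.

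A general shape involves $r$ moving tangent directions. We localize on the space $(\PP^1)^r$ of these directions. At a fixed point some directions have collided, and Proposition~\ref{collide} identifies the limit as a sum of toric Severi varieties, each with multiplicity one.

\subsection{Main results}\label{results}

Curves are always counted together with a labeling of their distinguished branches. Fix $d\ge2$ and $g\ge0$.

\begin{thm}\label{thmA}
Let $\sigma$ be a shape with $\mu<d$. The number of plane curves of degree $d$ and genus $g$ that have a point of shape $\sigma$ and pass through $3d+g+r+1-2\mu$ general points is
\[
\int \frac{t_2}{(t_2-t_1)^r}\sum_{(\epsilon,\pi)}\sgn(\epsilon)\,\Theta_{r+2}(\bv_{\epsilon,\pi}).
\]
The sum is over the collisions of $\sigma$. The list $\bv_{\epsilon,\pi}$ contains the vector $(0,m_A,m_A+1)$ for each positive block $A$ and the vector $(0,m_A+1,m_A)$ for each negative block $A$.
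\end{thm}

Here is the notation. A \emph{collision} of $\sigma$ is a pair $(\epsilon,\pi)$, where $\epsilon$ gives a sign to each class and $\pi$ is a partition of $\{1,\dots,s\}$ into \emph{blocks}. The elements of a block must lie in pairwise distinct classes, all of the same sign; this is the sign of the block. We write $m_A=\sum_{k\in A}m_k$, and $\sgn(\epsilon)$ is the product of the $r$ signs.

The integrand turns out to be a cubic polynomial $\phi$ in $t_0,t_1,t_2$, and
\[
\int\phi=\sum_{\rho\in S_3}\rho\Big(\frac{\phi}{(t_1-t_0)(t_2-t_0)(t_2-t_1)}\Big)
\]
is its integral over the variety of flags in $\PP^2$.

It remains to define $\Theta$. Let $\Lambda=\Z^3/\Z(1,1,1)$, with standard generators $e_0,e_1,e_2$. Let $\bv=(v_1,\dots,v_s)$ be any list of nonzero vectors in $\Z_{\ge0}^3$, each with at least one zero entry. Put
\[
d_j=d-\sum_k v_{kj},\qquad D(\bv)=g-1+s+d_0+d_1+d_2 .
\]
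A \emph{tropical curve of type $\bv$} is a connected trivalent parametrized tropical curve $\Gamma$ of genus $g$ in the plane $\Lambda_\R$. It has labeled ends with weighted directions $v_1,\dots,v_s$, and $d_j$ unlabeled ends with direction $e_j$. Its multiplicity is $m(\Gamma)=\prod|\det(v,v')|$, where the product is over the vertices and $v,v'$ are the weighted directions of two edges at the vertex.

For a general point $w\notin\Gamma$, let $u_j(\Gamma,w)$ be the number of times the ray $w+\R_{>0}e_j$ crosses $\Gamma$. An edge with weighted direction $v$ counts $|\det(v,e_j)|$ times. Choose $D(\bv)+k$ general points $w_i\in\Lambda_\R$ and put
\begin{equation}\label{theta}
\Theta_k(\bv)=\sum_{|I|=D(\bv)}\ \sum_{\Gamma}m(\Gamma)\prod_{i\notin I}\Big(\sum_{j=0}^2u_j(\Gamma,w_i)\,t_j\Big).
\end{equation}
The inner sum is over the finitely many tropical curves of type $\bv$ through the points $w_i$ with $i\in I$. We set $\Theta_k(\bv)=0$ if some $d_j$ is negative. By Proposition~\ref{class}, $\Theta_k(\bv)$ does not depend on the points.

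The next theorem is dual to the first.

\begin{thm}\label{thmB}
Let $\sigma$ be a shape with $\mu\le d$. Consider the plane curves of degree $d$ and genus $g$, together with a line $L$ and $s$ branches, such that
\begin{itemize}
\item the $k$th branch has intersection number $m_k$ with $L$;
\item two of these branches have the same center exactly when their labels are in the same class;
\item all other branches centered on $L$ are transverse to $L$.
\end{itemize}
The number of them through $3d+g+r+1-\mu$ general points is
\[
\int \frac{-t_0}{(t_1-t_0)^r}\sum_{(\epsilon,\pi)}\sgn(\epsilon)\,\Theta_{r+2}(\bv_{\epsilon,\pi}).
\]
Now $\bv_{\epsilon,\pi}$ contains $(0,1,m_A)$ for each positive block $A$ and $(1,0,m_A)$ for each negative block $A$.
\end{thm}

With $r=2$ and all $m_k=1$, this counts the curves with two ordinary multiple points of any multiplicities, both at unspecified positions. With $r=s$, it counts the curves with a hyperflex or a multitangent line of any kind.

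When all the conditions refer to a single flag, higher orders of contact can be prescribed and the formula is simpler.

\begin{thm}\label{thmC}
Let $s\ge1$, and let $v_k=(0,a_k,b_k)$ be nonzero vectors with $0\le a_k\le b_k$, $\sum a_k<d$ and $\sum b_k\le d$. Consider the plane curves of degree $d$ and genus $g$, together with a flag $p\in L$ and $s$ branches, such that the $k$th branch has multiplicity $a_k$ at $p$ and intersection number $b_k$ with $L$. The number of them through $D(\bv)+3$ general points is $\int\Theta_3(\bv)$.
\end{thm}

For example, the following lists of pairs $(a_k,b_k)$ give the curves of any degree and genus with one simple singularity and otherwise only nodes:
\[
\begin{array}{lll}
A_2\colon (2,3); & A_3\colon (1,2),(1,2); & A_4\colon (2,4);\\
D_5\colon (2,3),(1,1);\quad & D_6\colon (1,2),(1,2),(1,1);\quad & D_7\colon (2,4),(1,1);\\
E_6\colon (3,4); & E_7\colon (2,3),(1,2); & E_8\colon (3,5).
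\end{array}
\]
The triple point $D_4$ is covered by Theorem~\ref{thmA}.

We turn to rational curves in $\PP^n$, with $n\ge2$. Let $\Fl=G/B$ be the variety of flags $\F_0\supset\dots\supset\F_n\supset\F_{n+1}=0$ in the space of linear forms, and let $t_j=-c_1(\F_j/\F_{j+1})$. Let $v_1,\dots,v_s\in\Z^{n+1}$ be nonzero vectors with $0=v_{k0}\le\dots\le v_{kn}$. Put
\[
d_j=d-\sum_kv_{kj},\qquad D=n-3+s+\sum_jd_j,
\]
and assume that $d_1>0$ and $d_n\ge0$.

\begin{thm}\label{thmD}
Let $L_1,\dots,L_N\subset\PP^n$, $N\ge1$, be general linear subspaces of codimensions $c_i\ge2$. Let $\Omega\subset\Fl$ be a general translate of a Schubert variety of dimension $\sum(c_i-1)-D$. Consider the rational curves of degree $d$, together with $s$ branches and a flag in $\Omega$, such that a general form in $\F_j$ vanishes to order $v_{kj}$ on the $k$th branch. The number of them that meet $L_1,\dots,L_N$ is
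\[
\sum_J m_J\int_\Omega\ \prod_{i=1}^N \mathrm e_{|J_i|+c_i-n}\big(t_j:j\in J_i\big).
\]
\end{thm}

Here $\mathrm e_k$ is the elementary symmetric polynomial, and $J=(J_1,\dots,J_N)$ runs over the tuples of proper subsets of $\{0,\dots,n\}$ with $\sum|J_i|=(n-1)N-D$.

To define $m_J$, let $\Lambda=\Z^{n+1}/\Z(1,\dots,1)$, let $C(J_i)\subset\Lambda_\R$ be the relatively open cone spanned by the $e_j$ with $j\in J_i$, and choose general points $w_i\in\Lambda_\R$. Consider the trivalent rational tropical curves in $\Lambda_\R$ with the ends $v_k$, with $d_j$ labeled ends $e_j$, and with $N$ contracted ends, of which the $i$th lies in $w_i+C(J_i)$. For such a curve, the position of the first contracted end and the lengths of the bounded edges determine the positions of all contracted ends. This gives a map of lattices of the same rank,
\begin{equation}\label{matrix}
\Lambda\times\Z^{\{\text{bounded edges}\}}\longrightarrow\prod_{i}\Lambda/\langle e_j:j\in J_i\rangle .
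\end{equation}
The number $m_J$ is the sum of the absolute values of the determinants of these maps, divided by $\prod d_j!$.

A flex corresponds to the vector $(0,1,3,\dots,3)$. A tacnode corresponds to two copies of $(0,1,2,\dots,2)$, and a $k$-secant line to $k$ copies of $(0,0,1,\dots,1)$. These conditions involve only a partial flag, and one takes for $\Omega$ the Schubert variety that maps birationally onto the variety of partial flags.

\subsection{General remarks}

Several ingredients are borrowed. Sweeping a $B$-invariant variety by $G$ goes back to Kempf \cite{Kem}. Kerner \cite{Ke} uses flags in this way for curves without additional nodes, where the family for a fixed flag is a linear space. Lemma~\ref{degen} is a form of the ray-shooting theorem of Dickenstein, Feichtner and Sturmfels \cite[Theorem~2.2]{DFS}. Our dimension counts follow the pattern of \cite{CH}. For two ordinary multiple points, Proposition~\ref{collide} is a version of the formula of Abramovich, Bertram and Vakil \cite{AB,V1}. The one deep result that we use without proof is the correspondence theorem, Theorem~\ref{corr} below. What we add is formula \eqref{theta} for the equivariant class, the general collision formula, and their use to make the singular point move.

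We do not solve all the problems raised in \cite{Z}. The method needs the singularities to be attached to one point, one line, or one flag. It does not cover two cusps at independent positions, three noncollinear multiple points, or the singularities $A_k$ with $k\ge5$. For $n\ge3$ it covers neither two nodes nor curves of positive genus.

\section{Equivariant classes}

\subsection{Degenerating a cycle}

Let $x_0,\dots,x_n$ be coordinates on $\PP^n$, and let $B$ be the stabilizer of the flag $\F_j=\langle x_j,\dots,x_n\rangle$. The group $G$ acts diagonally on $(\PP^n)^N$. Let $h_i$ be the equivariant hyperplane class of the $i$th factor. Define the generators $t_j$ of $H_T^*(\mathrm{pt})$ by requiring that the hyperplane $x_j=0$ in that factor have class $h_i+t_j$.

Let $M$ be a variety of dimension at most $k$ with an action of $T$ and an equivariant map $\ev\colon M\to(\PP^n)^N$. We write $\ev_*[M]$ for the $k$-cycle obtained from the $k$-dimensional components of $M$ by taking the closures of their images, weighted by the degree of $\ev$. We assume that the image of each such component meets the dense torus.

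For a tuple $J$ of proper subsets $J_i\subset\{0,\dots,n\}$, let $O_J$ be the orbit of the dense torus on which the $j$th coordinate of the $i$th point vanishes exactly when $j\in J_i$. It has a standard affine neighborhood $O_J\times\C^{\sum|J_i|}$. Let $\pi_J$ be the projection of this neighborhood to $O_J$.

Let $K$ be the field of Puiseux series in $\tau$, with $\val\tau=1$. An element $w\in\Lambda^N$ defines a one-parameter subgroup $\tau^w$ of the dense torus. We call $w$ \emph{general} if it avoids a suitable finite union of hyperplanes. All our tropical counts are locally constant and invariant under scaling, so we may take $w$ integral.

\begin{lmm}\label{degen}
For general $w$, the $T$-equivariant class of $\ev_*[M]$ is
\[
\sum_{\dim O_J=k}m_J\prod_{i}\prod_{j\in J_i}(h_i+t_j).
\]
Here, for general $z\in O_J(\C)$, the coefficient $m_J$ is the number of points $b\in M(K)$ such that
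\[
\pi_J\big(\tau^{-w}\ev(b)\big)=z\qquad\text{and}\qquad \val\ev_i(b)\in w_i+C(J_i)\ \text{ for all }i .
\]
\end{lmm}

\begin{proof}
Let $W=\ev_*[M]$, and let $W_0$ be the limit of $\tau^{-w}W$ as $\tau\to0$. The closure of the orbit of the Chow point of $W$ under the dense torus is a projective toric variety. For general $w$ the limit is a fixed point of it; compare \cite{KSZ}. Thus $W_0=\sum m_J[\overline O_J]$ for some integers $m_J$. The degeneration commutes with $T$, so $W$ and $W_0$ have the same equivariant class. This gives the formula, and it remains to identify $m_J$.

The only component of $W_0$ through the point $(z,0)$ is $\overline O_J$, and it meets $\pi_J^{-1}(z)$ transversally there. By conservation of number, $m_J$ counts, with multiplicities, the $K$-points of $\tau^{-w}W\cap\pi_J^{-1}(z)$ that specialize to $(z,0)$. The complex points of $O_J$ are Zariski dense over $K$. Hence for general $z$ the fiber of $\pi_J\circ\tau^{-w}\circ\ev$ over $z$ is finite and reduced, and the boundary of the image of $M$ does not contribute. Specializing to $(z,0)$ is exactly the stated condition on valuations.
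\end{proof}

\subsection{Moving the flag}

Suppose that the action on $M$ extends to $B$ and that $\ev$ is $B$-equivariant. Then $G\times_BM$ maps to $\Fl\times(\PP^n)^N$. If $M$ parametrizes curves that satisfy a condition with respect to the standard flag, then $G\times_BM$ parametrizes the pairs consisting of a flag and a curve that satisfies the condition with respect to it.

\begin{lmm}\label{sweep}
Write the equivariant class of $\ev_*[M]$ as a polynomial $P(h,t)$. Let $\Omega\subset\Fl$ be a general translate of a Schubert variety, and let $L_i\subset\PP^n$ be general linear subspaces of codimensions $c_i$, with $\sum c_i=k+\dim\Omega$. The number of points of $G\times_BM$ over $\Omega\times\prod L_i$ is
\[
\int_{\Omega\times(\PP^n)^N}P(h,t)\prod_ih_i^{c_i},\qquad\text{where }t_j=-c_1(\F_j/\F_{j+1}).
\]
These points avoid any given subset of dimension less than $k+\dim\Fl$.
\end{lmm}

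\begin{proof}
We have $H_B^*=H_T^*$. The class of a $B$-invariant cycle $W$ therefore gives the class of $G\times_BW$ in $G\times_B(\PP^n)^N=\Fl\times(\PP^n)^N$. The class $-t_j$ is the equivariant Chern class of the line $\C x_j$, whose associated bundle is $\F_j/\F_{j+1}$. The claim now follows from Kleiman's transversality theorem for the action of $G\times G^N$.
\end{proof}

For $n=2$, expand $P$ in the basis $\prod h_i^{a_i}$, $0\le a_i\le2$, over $\Z[t_0,t_1,t_2]$. We call the coefficient of $1$ the \emph{constant term}. If all the $L_i$ are points, the number in Lemma~\ref{sweep} is the integral of the constant term over $\Omega$.

\section{Toric Severi varieties}

\subsection{Structure}

The following lemma is standard. We include the proof because we use each part of it.

\begin{lmm}\label{dim}
An irreducible family of distinct curves in $(\C^*)^2$, each of genus $g$ and with $e$ punctures, has dimension at most $e+g-1$. Suppose that equality holds and $e\ge4$. Then the general member has only nodes, and its closure in the toric surface of its Newton polygon is smooth along the boundary.
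\end{lmm}

\begin{proof}
Near a general member we may normalize the curves simultaneously. We may also assume that the punctures form sections along which the coordinates $x,y$ have constant orders. A tangent vector to the family gives the form
\[
\eta=\frac{\dot x}{x}\,\frac{dy}{y}-\frac{\dot y}{y}\,\frac{dx}{x}\in H^0\big(\Sigma,K_\Sigma(Q)\big),
\]
where $Q$ is the reduced divisor of punctures. The form vanishes only if the curve has no normal motion, so at a general member the assignment is injective. Since $h^0(K_\Sigma(Q))=e+g-1$, the inequality follows.

In the case of equality, every form occurs. Suppose that the general member, mapped to the toric surface, has a ramification point, two punctures with the same image, two tangent branches, or three branches through one point. Each of these gives a nontrivial linear condition on the restriction of $\eta$ to a divisor of degree at most $3$, and every $\eta$ satisfies it. If $e\ge4$, then $H^0(K_\Sigma(Q))$ surjects onto the sections over any such divisor. This is a contradiction.
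\end{proof}

Let $\bv$ be as in Subsection~\ref{results}. Denote by $\V(\bv)$ the variety of plane curves $f\colon\Sigma\to\PP^2$ of degree $d$ and genus $g$, with distinct points $q_1,\dots,q_s\in\Sigma$, such that $f^*x_j$ has order $v_{kj}$ at $q_k$ and all other zeros of $f^*(x_0x_1x_2)$ are simple. Such a curve has $s+d_0+d_1+d_2$ punctures, so $\dim\V(\bv)\le D(\bv)$.

For any family of curves, a subscript $N$ means that we add $N$ arbitrary points $y_i\in\Sigma$. We then put $\ev_i=f(y_i)$.

We use the correspondence theorem in the following form. It is \cite[Theorem~1]{Mi} when the ends have weight one. For ends of arbitrary weights, see \cite[Theorem~6.2]{Ty}, and see \cite{Bo} for the multiplicity in this form. The hypothesis on the ends holds for every nonempty family that occurs below.

\begin{thm}\label{corr}
Suppose that the ends are not all parallel, and let $D=D(\bv)$. Let $w_1,\dots,w_D\in\Lambda$ and $z_1,\dots,z_D\in(\C^*)^2$ be general. There are finitely many tropical curves $\Gamma$ of type $\bv$ through the $w_i$. Every curve in $\V(\bv)(K)$ through the points $\tau^{w_i}z_i$ tropicalizes to one of them, and exactly $m(\Gamma)$ curves tropicalize to $\Gamma$.
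\end{thm}

\subsection{The equivariant class}

\begin{prp}\label{class}
Let $N\ge D=D(\bv)$, and let $w_1,\dots,w_N$ be general. The equivariant class of the $(D+N)$-cycle $\ev_*[\V(\bv)_N]$ is
\[
\sum_{|I|=D}\ \sum_\Gamma m(\Gamma)\prod_{i\notin I}\Big(dh_i+\sum_ju_j(\Gamma,w_i)\,t_j\Big),
\]
with the sums as in \eqref{theta}. Its constant term is $\Theta_{N-D}(\bv)$.
\end{prp}

\begin{proof}
We apply Lemma~\ref{degen}. The relevant tuples $J$ satisfy $\sum|J_i|=N-D$. An empty $J_i$ requires the curve to pass through a general point, so $m_J=0$ if more than $D$ of the $J_i$ are empty. It follows that if $m_J\ne0$, then $J_i$ is empty for $i$ in a set $I$ of size exactly $D$, and $J_i=\{j_i\}$ for $i\notin I$.

The conditions with $i\in I$ are those of Theorem~\ref{corr}. Let $F$ be the equation of one of the curves that satisfy them, and let $\Gamma$ be its tropicalization. Fix $i\notin I$ and write $j=j_i$. Since $w$ is general, $w_i\notin\Gamma$. Thus a single term $c\,x_0^{u_0}x_1^{u_1}x_2^{u_2}$ of $F$ has least valuation at $w_i$.

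As we move along the ray $w_i+\R_{>0}e_j$, the exponent of $x_j$ in the term of least valuation drops by $|\det(v,e_j)|$ at each crossing of an edge $v$. It ends at $0$, because $x_j$ does not divide $F$. Hence $u_j=u_j(\Gamma,w_i)$.

The condition on $y_i$ fixes two homogeneous coordinates of $f(y_i)$. It requires the third to be $x_j=\tau^{w_{ij}}\zeta$ with $\val\zeta>0$. Substitute these coordinates into $F$ and divide by a power of $\tau$. We obtain a polynomial in $\zeta$ whose reduction is a nonzero multiple of $\zeta^{u_j}$. It has exactly $u_j$ roots of positive valuation, and for general $z$ they are nonzero and simple. Therefore
\[
m_J=\sum_\Gamma m(\Gamma)\prod_{i\notin I}u_{j_i}(\Gamma,w_i).
\]
Summing over the $j_i$ and using $u_0+u_1+u_2=d$, we obtain the claim.
\end{proof}

\begin{remark}
Let $Y(\bv)$ be the $D$-cycle in $|\mathcal O(d)|$ defined by $\V(\bv)$, and let $H$ be the equivariant hyperplane class of $|\mathcal O(d)|$. The universal curve has class $H+dh$, so the class in Proposition~\ref{class} equals $\int_{Y(\bv)}\prod_i(H+dh_i)$. Thus
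\begin{equation}\label{eqdeg}
\Theta_k(\bv)=\int_{Y(\bv)}H^{D+k}.
\end{equation}
For $k=0$ this is Mikhalkin's formula for the degree.
\end{remark}

The sum \eqref{theta} can often be evaluated by lattice paths. Write $\mathrm h_k$ for the complete symmetric polynomial, and $u\cdot t=\sum u_jt_j$.

\begin{crl}\label{paths}
Suppose that every $v_k$ is primitive in $\Lambda$, and let $\lambda$ be the number of ways to label the distinguished ends. Then
\[
\Theta_k(\bv)=\lambda\sum_\gamma\operatorname{mult}(\gamma)\,\mathrm h_k(\gamma_0\cdot t,\dots,\gamma_D\cdot t).
\]
Here $\gamma=(\gamma_0,\dots,\gamma_D)$ runs over Mikhalkin's increasing lattice paths in the Newton polygon. The number $\operatorname{mult}(\gamma)$ is the total multiplicity of the irreducible tropical curves that the algorithm of \cite[Section~7.2]{Mi} produces from $\gamma$.
\end{crl}

\begin{proof}
Put the $D+k$ points on a line of general slope, at rapidly increasing distances. Any $D$ of them form a configuration of the kind used in \cite{Mi}. A tropical curve through these $D$ points meets the line only at them. The $D+1$ intervals into which they cut the line lie in the regions dual to $\gamma_0,\dots,\gamma_D$. Choosing $I$ amounts to distributing the other $k$ points among these intervals, and this gives $\mathrm h_k$. A small perturbation makes the points general and changes no term of the sum.
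\end{proof}

\section{Conditions along a flag}

\subsection{Plane curves}

We prove Theorem~\ref{thmC}. Let $\mathcal S$ be the variety of curves that satisfy its conditions with respect to $p=(1:0:0)$ and $L=\{x_2=0\}$. It contains $\V(\bv)$. The connected group $B$ acts on $\mathcal S$ and preserves each component.

By moving the lines $x_0=0$ and $x_1=0$ with $B$, we see that on a general member of any component, $f^*x_j$ has order exactly $v_{kj}$ at $q_k$. This member has at most $s+d_0+d_1+d_2$ punctures, with equality exactly when it belongs to $\V(\bv)$. By Lemma~\ref{dim}, $\dim\mathcal S\le D(\bv)$, and $\V(\bv)$ is dense in every component of dimension $D(\bv)$. Hence $\ev_*[\mathcal S_N]=\ev_*[\V(\bv)_N]$. The theorem follows from Proposition~\ref{class} and from Lemma~\ref{sweep} with $\Omega=\Fl$. \qed

\medskip
The number of punctures is at least $s+d+1\ge4$. By Lemma~\ref{dim}, the curves we count have only nodes away from $L$, and the toric modification defined by the Newton polygon resolves their singularity at $p$. This identifies the singularities listed after Theorem~\ref{thmC}.

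\subsection{Rational curves in $\PP^n$}

We prove Theorem~\ref{thmD}. For the standard flag, the curves are given by distinct points $q_k\in\PP^1$ and by binary forms $f_0,\dots,f_n$ of degree $d$ such that $f_j$ vanishes on $\sum_kv_{kj}q_k$. These divisors increase with $j$, so $B$ preserves the condition. We obtain an irreducible $B$-variety $\mathcal S$ of dimension $D$. Its general member is birational onto its image: the ratio $f_2/f_1$ is not constant because $d_1>0$, and the arbitrary form $f_0$ separates the points of a general fiber of this ratio.

On a dense open subset of $\mathcal S_N$, the remaining zeros of the $f_j$ are simple and are distinct from each other, from the $q_k$, and from the $y_i$. Labeling these zeros gives a cover of degree $\prod d_j!$. This cover is $M_{0,e+N}\times(\C^*)^n$, where $e=s+\sum d_j$ and the second factor records $f(y_1)$.

We compute the coefficients of Lemma~\ref{degen} on this cover, by the usual argument in genus zero; compare \cite{NS,Gr}. A $K$-point determines a rational tropical curve whose $i$th contracted end lies at $\val f(y_i)$. There are finitely many combinatorial types. Hence for general $w$ the conditions of Lemma~\ref{degen} force the tree to be trivalent and the map \eqref{matrix} to have nonzero determinant.

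The tree defines a point of $\overline M_{0,e+N}$, at which the smoothing parameters of the nodes are local coordinates. The coordinates of $\pi_J\circ\ev$ are Laurent monomials in these parameters and in the coordinates of $f(y_1)$, multiplied by units of the local ring. The matrix of exponents is \eqref{matrix}. The tropical curve fixes the valuations of all the variables. The equations for their leading coefficients form a binomial system, whose solutions are simple and whose number is the absolute value of the determinant. Each solution lifts uniquely by Hensel's lemma.

So the coefficients of Lemma~\ref{degen} are the numbers $m_J$ of Subsection~\ref{results}. Finally,
\[
\int_{\PP^n}h_i^{c_i}\prod_{j\in J_i}(h_i+t_j)=\mathrm e_{|J_i|+c_i-n}(t_j:j\in J_i),
\]
and Lemma~\ref{sweep} gives the theorem. \qed

\section{Singular points of arbitrary shape}

\subsection{Summary}

We prove Theorems~\ref{thmA} and~\ref{thmB} together, using a toric surface $S$, a boundary curve $E\subset S$, a class $\beta$, and an integer $b$.
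\begin{itemize}
\item For Theorem~\ref{thmA}, $S$ is the blowup of $\PP^2$ at $p=(1:0:0)$, the curve $E$ is the exceptional curve, $\beta=dh-\mu E$, and $b=0$.
\item For Theorem~\ref{thmB}, $S=\PP^2$, $E=\{x_2=0\}$, $\beta=dh$, and $b=d-\mu$.
\end{itemize}
Let $E'$ be the rest of the toric boundary. In both cases $E'\sim-K_S-E$ is ample, $E'\cdot E=2$, and $E\cdot\beta=\mu+b$. Put
\[
\kappa=E'\cdot\beta,\qquad D=\kappa+b+g-1 .
\]
Thus $\kappa=3d-2\mu$ in the first case and $\kappa=2d$ in the second, so $\kappa\ge4$. In both theorems the number of points is $N=D+r+2$, and $D(\bv_{\epsilon,\pi})=D$ for every collision.

The curve $E$ has two $T$-fixed points $\xi_\pm$, where it meets $E'$. Let $\xi_+$ be the direction of the line $x_2=0$ in the first case and the point $(1:0:0)$ in the second. The equivariant Euler class of $T_{\xi_\pm}E$ is $\pm\alpha$, where $\alpha=t_2-t_1$ in the first case and $\alpha=t_1-t_0$ in the second.

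A branch at $\xi_\pm$ that has intersection number $m_A$ with $E$ and $1$ with $E'$ gives a branch in $\PP^2$. The orders of $x_0,x_1,x_2$ on it form the vector that the theorem assigns to a block $A$ of sign $\pm$.

Write $c(k)$ for the class of $k$. Let $\M$ be the variety of tuples $(\xi,f,q_1,\dots,q_s)$ such that
\begin{itemize}
\item $\xi\in E^r$ has pairwise distinct coordinates;
\item $f\colon\Sigma\to S$ is a curve of genus $g$ and class $\beta$, and the $q_k\in\Sigma$ are distinct points with $f(q_k)=\xi_{c(k)}$;
\item $f^*E$ is the sum of $\sum m_kq_k$ and of $b$ further distinct points.
\end{itemize}
These are the curves of the two theorems, with the point $p$ or the line $L$ held fixed. Let $\overline Y$ be the closure of the image of $\M$ in $E^r\times|\mathcal O(d)|$, and let $\mathcal Y$ be the $(D+r)$-cycle that $\M$ defines there. We identify a choice of signs $\epsilon$ with a $T$-fixed point of $E^r$.

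\begin{prp}\label{collide}
The fibers of $\overline Y\to E^r$ have dimension at most $D$. The fiber of the cycle $\mathcal Y$ over $\epsilon$ is $\sum_\pi Y(\bv_{\epsilon,\pi})$, where the sum is over all $\pi$ such that $(\epsilon,\pi)$ is a collision.
\end{prp}

We first deduce the theorems. Pull $\mathcal Y$ back to the $N$-fold fiber power of the universal plane curve and push it forward to $E^r\times(\PP^2)^N$. These operations are flat pullback and proper pushforward, so they commute with restriction to $\epsilon$. The localization formula on $E^r$ \cite{EG} and Proposition~\ref{collide} give
\[
\ev_*[\M_N]=\sum_{(\epsilon,\pi)}\frac{\ev_*[\V(\bv_{\epsilon,\pi})_N]}{\sgn(\epsilon)\,\alpha^r}.
\]
By Proposition~\ref{class}, the constant term of this class is
\[
\alpha^{-r}\sum_{(\epsilon,\pi)}\sgn(\epsilon)\,\Theta_{r+2}(\bv_{\epsilon,\pi}).
\]
In particular, this expression is a polynomial.

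The group $B$ acts on $\M$, so Lemma~\ref{sweep} applies. For Theorem~\ref{thmA}, let $\Omega$ consist of the flags whose line passes through a general point. It has class $t_2$ and maps birationally onto the plane of points $p$. For Theorem~\ref{thmB}, let $\Omega$ consist of the flags whose point lies on a general line. It has class $-t_0$ and maps birationally onto the plane of lines $L$. Both theorems follow. \qed

\subsection{The limit curves}

\begin{lmm}\label{limits}
The fiber of $\overline Y$ over $\epsilon$ has dimension at most $D$. Suppose that an arc in $\M$ tends to a general point of a $D$-dimensional component of this fiber. Then there is a partition $\pi$, with each block of constant sign, such that the maps $f$ tend to a member $f_0$ of $\V(\bv_{\epsilon,\pi})$. For each block $A$, the points $q_k$ with $k\in A$ tend to the corresponding marked point $q_A$.
\end{lmm}

\begin{proof}
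(1) Every point of the fiber is the limit of an arc in $\M$. After a base change, the maps along the arc tend to a stable map $f_0\colon\Sigma_0\to S$. There are finitely many combinatorial types of such limits, and we bound the dimension of the family of image cycles of each type.

Let $a$ be the total degree of $f_0$ over $E$. Let $\Sigma_1,\dots,\Sigma_\nu$ be the normalizations of the components that are neither contracted nor mapped to $E$. We may assume $\nu\ge1$, since otherwise the image does not move. Let $g_j$ be the genus of $\Sigma_j$, let $\kappa_j\ge1$ be its degree on $E'$, and let $b_j$ be the number of its points that map to $E^\circ=E\setminus\{\xi_\pm\}$. Then $\sum\kappa_j=\kappa-2a$.

The image of $\Sigma_j$ is either a component of $E'$ or a curve that meets the torus, has genus at most $g_j$, and has at most $\kappa_j+b_j$ punctures. By Lemma~\ref{dim}, it moves in a family of dimension at most $\kappa_j+b_j+g_j-1$. If it meets the torus, equality requires $f_0|_{\Sigma_j}$ to be birational and the pullback of $E'$ to be reduced.

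(2) Consider the union of the other components of $\Sigma_0$, and contract each of its connected components to a point. For a point $x$ of the resulting connected space, let $n_x$ be the number of its preimages in $\bigsqcup\Sigma_j$. Let $n_x'\le n_x$ be the number of those that map to $E^\circ$. Comparing genera gives
\[
\sum_j(g_j-1)+\sum_x(n_x-1)\le g-1 .
\]
Thus the image cycle moves in a family of dimension at most
\begin{equation}\label{count}
\kappa-2a+g-1+\sum_x(n_x'-n_x+1).
\end{equation}
A term of the sum is at most $1$, and it is at most $0$ if $n'_x=0$.

A point $x$ with $n'_x>0$ corresponds to a connected component $Z$ of $f_0^{-1}(E)$. At most $a$ of these components dominate $E$. Each of the others maps to a point of $E^\circ$. For such a $Z$, the number of points of $f^*E$ that tend to $Z$ is the sum of the intersection numbers with $E$ at the $n_x$ preimages of $x$, so it is at least $n_x$. None of these points is a $q_k$, since $f(q_k)$ tends to $\xi_\pm$. Hence there are at most $b$ such components, and \eqref{count} is at most $D-a$.

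(3) Suppose that the dimension is $D$. Then $a=0$, and there are exactly $b$ components $Z$ over points of $E^\circ$. Each of them absorbs exactly one of the $b$ unmarked points, so $n_x=1$ for each of them. Equality in \eqref{count} gives $n_x=1$ at all other points as well. Since the space is connected, $\nu=1$.

Equality also gives $g_1=g$, the map $f_0|_{\Sigma_1}$ is birational, and the pullback of $E'$ is reduced. Thus, once the markings are forgotten, the stable limit is $f_0|_{\Sigma_1}$. The points of $\Sigma_1$ over $\xi_\pm$ are the limits of the $q_k$, and this defines $\pi$. At $q_A$ the intersection number with $E$ is $m_A$ and that with $E'$ is $1$. All other intersections with the boundary are simple, so $f_0\in\V(\bv_{\epsilon,\pi})$.
\end{proof}

The map $\overline Y\to E^r$ is proper and equivariant, and the closure of every $T$-orbit in $E^r$ contains a fixed point. By semicontinuity, all fibers have dimension at most $D$. This is the first claim of Proposition~\ref{collide}.

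\subsection{The multiplicities}

Let $\pi$ be a partition whose blocks have constant sign, and let $f_0$ be a general member of a $D$-dimensional component of $\V(\bv_{\epsilon,\pi})$. As a map to $S$ it is an immersion. In the torus this holds by Lemma~\ref{dim}, and at each puncture $f_0$ is transverse to a boundary curve. Its normal bundle $\mathcal N$ satisfies
\begin{equation}\label{normal}
\deg\mathcal N\Big(-\sum_Am_Aq_A\Big)=2g-2+\kappa+b\ge2g+2 .
\end{equation}
So the space $U$ of all small deformations of $f_0$, with varying domain, is smooth with tangent space $H^0(\mathcal N)$.

Choose toric coordinates $(x,y)$ at $\xi_\pm$ with $E=\{y=0\}$ and $E'=\{x=0\}$. For $f\in U$, the function $x$ is a coordinate on the domain near $q_A$, and the curve is a graph $y=\varphi_A(x)$. Let $\Phi_A(f)$ be the Weierstrass polynomial of $\varphi_A$, which is monic of degree $m_A$. Up to an isomorphism of its target, the differential of
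\[
\Phi=(\Phi_A)\colon U\longrightarrow\prod_A\C^{m_A}
\]
is the restriction of $H^0(\mathcal N)$ to the divisor $\sum m_Aq_A$. It is surjective by \eqref{normal}. Therefore
\[
U_\pi=\Big\{(\xi,f):\ \Phi_A(f)=\prod_{k\in A}\big(x-x(\xi_{c(k)})\big)^{m_k}\ \text{ for all }A\Big\}
\]
is smooth over a neighborhood of $\epsilon$ in $E^r$. Its fiber over $\epsilon$ is a neighborhood of $f_0$ in $\V(\bv_{\epsilon,\pi})$, with the reduced structure.

Consider a point of $\M$ with $f$ close to $f_0$ and with $q_k$ close to $q_A$ for $k\in A$. It lies in $U_\pi$, and $x(q_k)=x(\xi_{c(k)})$. The points $q_k$ are distinct and $x$ is injective near $q_A$. Hence the elements of each block lie in distinct classes, which means that $(\epsilon,\pi)$ is a collision. Conversely, suppose that $(\epsilon,\pi)$ is a collision. Then every point of $U_\pi$ at which the coordinates of $\xi$ are distinct comes from exactly one such point of $\M$.

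Together with Lemma~\ref{limits}, this describes $\mathcal Y$ near a general point of any component of its fiber over $\epsilon$. It is the sum of the images of the spaces $U_\pi$, with one summand for each collision $(\epsilon,\pi)$ and each member of $\V(\bv_{\epsilon,\pi})$ that has the given image. Each $U_\pi$ is smooth over $E^r$ and maps injectively to $E^r\times|\mathcal O(d)|$, so each summand contributes its fiber once. This completes the proof of Proposition~\ref{collide}. \qed

\begin{remark}
Every $(D+r)$-dimensional component of $\M$ dominates $E^r$, and so meets some $U_\pi$. Its general member is thus an immersion. The deformations that fix $\xi$ are given by a line bundle of degree at least $2g+2$, which separates any three points. As in Lemma~\ref{dim}, the curves we count have only nodes away from $E$, and their branches transverse to $E$ are transverse to each other.

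Raising some $m_k$ lowers $D+r$. So if a curve with two ordinary multiple points passes through the required number of general points, its branches at these two points are transverse to the line joining them. The same count shows that its other intersections with the line are transverse. This justifies the interpretation given after Theorem~\ref{thmB}.
\end{remark}

\section{Low-degree numbers}

We compare the formulas with known numbers. Put $\mathsf p=-t_0$ and $\mathsf l=t_2$. On the flag variety, $t_1=\mathsf p-\mathsf l$ and
\[
\int\mathsf p^2\mathsf l=\int\mathsf p\,\mathsf l^2=1,\qquad \mathsf p^3=\mathsf l^3=0 .
\]
The lattice point $(i,j)$ stands for the monomial $x_0^{d-i-j}x_1^ix_2^j$ and has weight $(2i+j-d)\mathsf p+(j-i)\mathsf l$. For a set $\Delta$ of lattice points, $\mathrm h_k(\Delta)$ denotes $\mathrm h_k$ of their weights. We order lattice points by $i-\varepsilon j$, with $\varepsilon>0$ small.

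For cuspidal cubics, $\Delta=\{(0,2),(3,0),(2,1),(1,2),(0,3)\}$. There is one path, and Theorem~\ref{thmC} gives the classical number $\int\mathrm h_3(\Delta)=24$.

For curves with one additional node, each path omits one lattice point $u$, and $\mathrm h_3(\Delta\setminus u)=\mathrm h_3(\Delta)-(u\cdot t)\,\mathrm h_2(\Delta)$. Let $m_u$ be the multiplicity of this path, and put $M=\sum m_u$ and $R=\sum m_u\,u\cdot t$. By Corollary~\ref{paths}, the number of unlabeled curves is
\[
M\int\mathrm h_3(\Delta)-\int R\,\mathrm h_2(\Delta).
\]
For quartics, the polygon is cut out by $2i+3j\ge6$ for a cusp and by $i+2j\ge4$ for a tacnode. The multiplicities $m_u$ are as follows; those not shown are zero.
\[
\begin{array}{c|ccccccc}
u&(0,2)&(1,3)&(1,2)&(2,2)&(2,1)&(3,1)&(3,0)\\ \hline
\text{cusp}&1&2&4&1&5&1&1\\
\text{tacnode}&1&2&4&1&2&0&-
\end{array}
\]
We obtain
\[
\begin{array}{c|c|cccc|c}
&g&M&R&\int\mathrm h_3&\int R\,\mathrm h_2&\text{curves}\\ \hline
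\text{cusp}&1&15&12\mathsf p&72&240&840\\
\text{tacnode}&0&10&4\mathsf p+8\mathsf l&200&704&1296
\end{array}
\]
The first number agrees with the count of quartics with a node and a cusp in \cite{Ka}. The second is the number of rational tacnodal quartics in \cite[Table~2]{Z}.

Finally, apply Theorem~\ref{thmB} with $d=4$, $g=3$, $m_1=m_2=2$ and $r=2$. The curves are smooth, so the collisions with two blocks of the same sign contribute nothing. Each of the other four families is dense in a coordinate subspace. Let $C$ be the list of weights of the ten monomials divisible by $x_2$. By \eqref{eqdeg}, the number is
\[
\int\mathsf p\,\frac{\mathrm h_4(4t_1,C)-2\mathrm h_4(2t_0+2t_1,C)+\mathrm h_4(4t_0,C)}{(t_1-t_0)^2}
=8\int\mathsf p\,\mathrm h_2(4t_0,2t_0+2t_1,4t_1,C)=56 .
\]
These are the $28$ bitangents of a smooth quartic, each with two labelings of its points of contact.

\end{document}
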